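\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\CAT}{CAT}

\title{Automatic structures and nonpositively curved 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finite nonpositively curved piecewise Euclidean $2$--complex whose fundamental group is not automatic. In particular, $2$--dimensional $\CAT(0)$ groups need not be biautomatic.

The complex is made of triangles of five shapes, and some of its angles are irrational multiples of $\pi$. We show that such angles cannot be avoided: a group acting properly and cocompactly on a $\CAT(0)$ complex of Euclidean triangles with angles in $\pi\mathbb{Q}$ is biautomatic. This proves the conjecture of Levitt and McCammond on triangle-square complexes.

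\medskip\noindent
\textbf{AMS Classification numbers}\quad Primary: 20F67. Secondary: 20F10, 52C23, 57M20.

\noindent
\textbf{Keywords}\quad Automatic group, biautomatic group, nonpositive curvature, substitution tiling.
\end{abstract}

\section{Introduction}

Nonpositive curvature and automaticity are two ways of extending the theory of word hyperbolic groups, one geometric and the other algorithmic. The first general link between them was found in dimension two. Gersten and Short \cite{GS90,GS91} proved biautomaticity for the groups of nonpositively curved $2$--complexes made of squares, or of any one of the three Euclidean Coxeter triangles. Hruska \cite{Hr} obtained the same conclusion for cells of arbitrary shape when the flats are isolated, and pointed out that without this hypothesis even automaticity was unknown.

Whether every $2$--dimensional $\CAT(0)$ group is biautomatic is Question~43 in the list of Farb, Hruska and Thomas \cite{FHT}; see \cite{Kan} for a recent account. The first main result of this article is a negative answer, which applies to automaticity as well. By a \emph{triangle complex} we mean a piecewise Euclidean $2$--complex whose $2$--cells are triangles of any shapes.

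\begin{thm}\label{thm:No}
There is a finite nonpositively curved triangle complex whose fundamental group is not automatic.
\end{thm}

One of the angles in the example is $\arctan 2$. The second main result shows that any such triangle complex must have an irrational angle.

\begin{thm}[Rational angles $\Rightarrow$ Biautomatic]\label{thm:Yes}
Let $X$ be a $\CAT(0)$ triangle complex all of whose angles are rational multiples of $\pi$. Every group acting properly and cocompactly on $X$ by cellular isometries is biautomatic.
\end{thm}

There is no hypothesis on the flats, the links or the edge lengths of $X$, and the group may have torsion.

\subsection{Historical background}

The results of Gersten--Short have been extended to $\CAT(0)$ cube complexes \cite{NR}, systolic complexes \cite{JS}, Helly graphs \cite{Helly}, many buildings \cite{Nos,Sw} and $2$--dimensional Coxeter groups \cite{MOP}. The isolated flats case rests on relative hyperbolicity \cite{HK} and a theorem of Rebbechi \cite{Reb}.

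Levitt and McCammond \cite[Conjecture~1.2]{LMc} conjectured biautomaticity for complexes that mix equilateral triangles with squares. Kandybo \cite{Kan} showed that the paths they proposed need not fellow travel. The paths used here are modelled on Noskov's combing of Euclidean buildings \cite{Nos}, which follows the extreme rays of a Weyl chamber in a fixed order. We define them using a rational perturbation of the metric.

In the negative direction, Leary and Minasyan \cite{LMi} found $\CAT(0)$ groups that are not biautomatic, and Hughes and Valiunas \cite{HV} found others. These act on the product of a tree with a Euclidean or hyperbolic plane, so they are $3$--dimensional. We take from \cite{LMi} the idea that an irrational rotation conflicts with a finite automaton. There the rotation commensurates a lattice in the plane. Here it comes from an aperiodic tiling similar to the pinwheel tiling of Conway and Radin \cite{Rad}.

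Substitution tilings can be enforced by finitely many coloured tiles \cite{Goo}, but the resulting complexes need not be nonpositively curved. Kari and Papasoglu \cite{KP} found an aperiodic set of square tiles that does satisfy the link condition. Theorem~\ref{thm:Real} below achieves the link condition for a large class of substitutions, including some whose tiles occur in infinitely many orientations.

\subsection{Applications}

The barycentric subdivision of a regular polygon has rational angles. Theorem~\ref{thm:Yes} therefore contains the Levitt--McCammond conjecture.

\begin{cor}
The fundamental group of a finite nonpositively curved $2$--complex made of regular Euclidean polygons is biautomatic.
\end{cor}

A group with an automatic subgroup of finite index is automatic \cite{Ep}. Combining our two theorems with \cite{NR,JS,Helly} gives the following.

\begin{cor}
There is a finite nonpositively curved triangle complex $Y$ such that no finite index subgroup of $\pi_1Y$ acts properly, cocompactly and cellularly on a $\CAT(0)$ triangle complex with rational angles, a $\CAT(0)$ cube complex, a systolic complex or a Helly graph.
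\end{cor}

\subsection{Summary of the sections}

Section~\ref{sec:Background} collects the results that we quote. In Section~\ref{sec:Subst} we describe the tiling and state the Realization Theorem, which places it in the universal cover of a finite nonpositively curved complex. We build an infinite complex with the required properties in Section~\ref{sec:Tree} and find a suitable finite quotient in Section~\ref{sec:Finite}. In Section~\ref{sec:No} we prove Theorem~\ref{thm:No} by differentiating the length of normal forms.

The remaining sections are independent of Sections \ref{sec:Subst}--\ref{sec:No}. In Section~\ref{sec:Norms} we replace the Euclidean metric of a complex with rational angles by a polygonal norm with integer coefficients. Section~\ref{sec:Normal} shows that a local condition singles out one geodesic between any two points. In Section~\ref{sec:Yes} we show that these geodesics fellow travel and prove Theorem~\ref{thm:Yes}.

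\section{Triangle complexes and automatic groups}\label{sec:Background}

The \emph{link graph} of a triangle complex has a vertex for each end of each edge. It has an edge for each corner of each triangle, of length equal to the angle at that corner. A complex with finitely many shapes is nonpositively curved if and only if its link graph has no cycle of length less than $2\pi$ \cite[II.5.2, II.5.6]{BH}. When constructing a complex we specify only its edges and the way its triangles are glued to them. The vertices are then the components of the link graph.

Every nullhomotopic edge loop in a combinatorial $2$--complex bounds a reduced disc diagram, and a reduced map induces immersions of links. We refer to \cite{MW} and \cite[\S4]{Hr} for these facts and for the Combinatorial Gauss--Bonnet Theorem.

For a word $w$ in the generators of a group, $\bar w$ denotes its value and $w(t)$ the value of its prefix of length $t$. We put $w(t)=1$ for $t\le0$ and $w(t)=\bar w$ for $t\ge|w|$.

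\begin{thm}[{\cite[2.5.1, 2.3.2, 2.3.9]{Ep}}]\label{thm:Auto}
If $G$ is automatic, then there are a finite generating set, a regular language $\mathcal L$ containing exactly one word $w_g$ for each $g\in G$, and a constant $K$ such that for all $g,g'$ and $t$,
\[
 \bigl||w_g|-|w_{g'}|\bigr|\le K\,d(g,g')
 \quad\text{and}\quad
 d\bigl(w_g(t),w_{g'}(t)\bigr)\le K\,d(g,g').
\]
\end{thm}

The next result is a special case of \'Swi\k{a}tkowski's theorem on regular path systems \cite[Theorem~1.1]{Sw}. Regularity holds because an automaton needs to remember only the last edge.

\begin{thm}\label{thm:Sw}
Let $G$ act properly and cocompactly on a connected graph. Let $\mathcal P$ be the set of edge paths whose subpaths of length two all belong to a given $G$--invariant set. Suppose that any two vertices of some orbit are joined by a path in $\mathcal P$. Suppose also that there is a constant $K$ such that $d(\alpha(t),\alpha'(t))\le K(r+1)$ for all $t$, whenever $\alpha,\alpha'\in\mathcal P$ start at most $r$ apart and end at most $r$ apart. Then $G$ is biautomatic.
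\end{thm}

\section{Substitutions}\label{sec:Subst}

In this section we describe the tiling behind Theorem~\ref{thm:No}. If $\Delta$ is a triangle in the plane, the \emph{standard subdivision} of $n\Delta$ cuts it into $n^2$ triangles congruent to $\Delta$, using lines parallel to its sides.

\begin{defn}[Admissible substitution]
A \emph{substitution} consists of an integer $n\ge10$, a finite set of triangles in the plane called \emph{shapes}, and an edge-to-edge triangulation of $n\Delta$ for each shape $\Delta$. The triangles of $n\Delta$ are its \emph{children}. Each child is \emph{marked}, that is, presented as the image of a shape under a specified isometry. The substitution is \emph{admissible} if
\begin{enumerate}
\item no shape has an obtuse angle,
\item every triangle of the standard subdivision that meets $\partial(n\Delta)$ is a child, and
\item every child with a side on $\partial(n\Delta)$ is marked as a translate of $\Delta$.
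\end{enumerate}
\end{defn}

Iteration gives an edge-to-edge triangulation of $n^k\Delta$ by marked triangles.

\begin{prop}\label{prop:Pinwheel}
There is an admissible substitution having a shape $I$ such that
\begin{enumerate}
\item $n^2\Delta$ contains a copy of $I$ for every shape $\Delta$, and
\item the set $\Sigma_k\subset O(2)$ of linear parts of the markings of copies of $I$ in $n^kI$ satisfies $|\Sigma_k|\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
We use five shapes, with side lengths
\begin{gather*}
 I=(1,1,\sqrt2),\qquad I'=(\sqrt2,\sqrt2,2),\qquad I''=(\sqrt5,\sqrt5,\sqrt{10}),\\
 P=(1,2,\sqrt5),\qquad J=(2,\sqrt5,\sqrt5).
\end{gather*}
None is obtuse. Give $I$ the vertices $(0,0),(1,0),(0,1)$. Take $n$ large, and alter each standard subdivision in one region far from the boundary, as follows.

In $nI'$, cut two triangles with a common hypotenuse into four copies of $I$. In $nJ$, cut two triangles with a common side of length $2$ into four copies of $P$. In $nP$, two $1\times2$ rectangles with a common long side form a square with six boundary edges. Cone these edges to the centre, obtaining four copies of $I$ and two of $I'$.

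In $nI''$, choose coordinates in which the grid of squares is spanned by $(2,1)$ and $(-1,2)$. Replace the four squares at the origin by the triangles
\begin{gather*}
 [(1,1),(2,1),(1,3)],\qquad [(1,1),(1,3),(-1,2)],\\
 [(1,1),(-1,2),(-1,1)],\qquad [(0,0),(1,1),(-1,1)]
\end{gather*}
and their images under quarter turns. These have shapes $P$, $J$, $P$ and $I'$.

In $nI$, translate coordinates so that $[-1,4]^2$ is a union of grid squares far from the boundary. The square with vertices $(2,0),(3,2),(1,3),(0,1)$ cuts four copies of $P$ from $[0,3]^2$. Divide it into two copies of $I''$ along the diagonal from $(2,0)$ to $(1,3)$. The long leg of each copy of $P$ borders a $2\times1$ rectangle outside $[0,3]^2$. Divide that rectangle into a copy of $I'$ having this leg as hypotenuse and two copies of $I$.

Property (1) is now clear. Mark one interior child of $nI$ as a copy of $I$ with linear part the reflection $\rho$ fixing $(1,1)$. Mark the two copies of $I''$ so that they are mirror images in their common side, and let $\rho'$ be the linear reflection fixing the direction $(-1,3)$ of that side. The other interior markings are arbitrary.

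We have $1\in\Sigma_1$ and $\Sigma_k\Sigma_l\subset\Sigma_{k+l}$, so the $\Sigma_k$ increase to a semigroup. It contains $\rho$, and by (1) it contains $A$ and $\rho'A$ for some $A$. If it were finite, it would be a group containing $\rho\rho'$. But $\rho\rho'$ has trace $-6/5$, which is not an algebraic integer, so it has infinite order.
\end{proof}

\begin{thm}[Realization Theorem]\label{thm:Real}
For every admissible substitution there are a finite nonpositively curved triangle complex $Y$ and a map $f\colon Y\to Y$ with the following properties.
\begin{enumerate}
\item Each triangle of $Y$ is identified with a shape, and every shape occurs.
\item On a triangle of shape $\Delta$, the map $f$ is the dilation $\Delta\to n\Delta$ followed by a map taking each child onto a triangle of $Y$ according to its marking.
\item The maps $n^k\Delta\to Y$ given by the iterates $f^k$ lift to isometric embeddings in the universal cover of the relevant component of $Y$.
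\end{enumerate}
\end{thm}

The proof occupies the next two sections. Throughout them we fix an admissible substitution and an integer $R\ge2\pi/\theta_0$, where $\theta_0$ is the smallest angle of a shape.

\section{A tree of subdivided triangles}\label{sec:Tree}

In this section we construct an infinite complex $\widehat Y$ on which the substitution is defined, and we verify the link condition. The $2$--cells of our complexes will be called \emph{tiles}.

We begin with the rule for substituting edges. Choose a finite group $\Theta$, elements $d_1,\dots,d_{n-1}$ with $d_1\cdots d_{n-1}=1$, and a homomorphism $\chi\colon\Theta\to\Z/(n-1)$ with $\chi(d_i)=1$, such that the following holds.
\begin{itemize}
\item[(A)] No nonempty freely reduced word of length at most $R$ in the $d_i$, with exponents alternating between $1$ and $-1$, is trivial in $\Theta$.
\end{itemize}
Such words are nontrivial in $\langle d_1,\dots,d_{n-1}\mid d_1\cdots d_{n-1}\rangle$ by Dehn's algorithm, since this presentation has no pieces. That group is free, hence residually finite, so $\Theta$ exists. Put $z_i=d_1\cdots d_{i-1}$, so that $z_1=z_n=1$. A \emph{bundle} is a set of directed edges of equal length on which $\Theta$ acts simply transitively from the right. The substitution will replace an edge $e$ by the path $ez_1,\dots,ez_n$.

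A \emph{type} is a shape together with a direction on each side. For each type $t$ of shape $\Delta$, direct the edges of $n\Delta$ so that all children with a side on the boundary have type $t$. This is possible because no two of them share an edge. Every child now has a type.

Form a complex $A_t$ from $n\Delta$ by identifying the three corner children by translations. The resulting tile is the \emph{root}. Each side of $n\Delta$ becomes a directed path $e_1,\dots,e_n$ in which $e_1=e_n$ is a side of the root. Declare that $e_i=e_1z_i$, and add isolated edges to complete these edges to a bundle. The three bundles so obtained are \emph{outer}. Complete every other edge of $A_t$ to a bundle of its own. Since the subdivision is standard near the boundary, we have the following.
\begin{itemize}
\item[(B)] The sides of a tile of $A_t$ lie in three different bundles. Two distinct tiles of $A_t$ have at most one bundle in common.
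\end{itemize}
Indeed, only the root has sides in two outer bundles, and two other tiles with sides in the same outer bundle are never adjacent in $n\Delta$.

Let $\Gamma$ be the directed graph whose vertices are the types, with an edge from $t$ to the type of $c$ for each non-root tile $c$ of $A_t$. Its components can be treated separately, so assume it is connected. Let $T$ be its universal cover and $F$ the free group of deck transformations.

For each vertex $\tau$ of $T$ over a type $t$, take a copy $A_\tau$ of $A_t$. For each edge $\tau\to\sigma$, identify the corresponding tile of $A_\tau$ with the root of $A_\sigma$, and extend this identification $\Theta$--equivariantly to the three bundles of that tile. The result is $\widehat Y$. The edges and tiles of each $A_\tau$ inject into $\widehat Y$ because $T$ is a tree. Each tile is the root of exactly one $A_\tau$, so we identify tiles with vertices of $T$.

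A child along a side has the same type as its parent. Unique lifting of edges of $\Gamma$ therefore gives the following, where $\tau=\sigma$ if $i\in\{1,n\}$.
\begin{itemize}
\item[(C)] Given a tile $\sigma$, a side $s$ of $\sigma$ and $1\le i\le n$, there is exactly one side of one tile $\tau$ along which $\sigma$ is the $i$th child, with $s$ lying on that side.
\end{itemize}

\begin{prop}\label{prop:Link}
The link graph $L$ of $\widehat Y$ has no cycle of length less than $2\pi$.
\end{prop}

\begin{proof}
We pass to a simpler quotient $\bar L$ with the same edges. In a bundle $e\Theta$, label the initial end of $ez$ by $\chi(z)$ and its terminal end by $\chi(z)+1$. Identify ends in the same bundle that have equal labels. This relation does not depend on the choice of $e$.

Consider a copy $A_\tau$. An interior vertex of $n\Delta$ gives a cycle of length $2\pi$ in $\bar L$. The vertex between $e_i$ and $e_{i+1}=e_id_i$ on a side gives a path of three corners in $L$, from the terminal end of $e_i$ to the initial end of $e_id_i$. In $\bar L$ this path closes up to a cycle of length $\pi$, which we call a \emph{trigon} of \emph{index} $i$. The image of its endpoints is its \emph{apex}, its two edges at the apex are its \emph{legs}, and the third edge is its \emph{base}. We call both kinds of cycle \emph{polygons}.

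\begin{claim}\label{claim:Build}
$\bar L$ can be built by successively adding isolated vertices and attaching polygons along one edge, one vertex or the empty set.
\end{claim}

Apart from isolated vertices, the part of $\bar L$ coming from $A_\tau$ has one component for each vertex in the image of $n\Delta$. At a vertex of the root this component consists of two trigons sharing the corner of the root. Elsewhere it is a single polygon. Each bundle contributes at most one vertex to each component.

Two outer bundles meet only at one vertex of the root, and an edge that is not outer has at most one endpoint on $\partial(n\Delta)$. So two bundles of a tile $\sigma$ contribute to the same component only at the vertex between the corresponding sides of $\sigma$. Hence the subgraph formed by the corners and bundles of $\sigma$ meets each component in one edge, one vertex or nothing. Adding the copies $A_\tau$ one at a time along $T$ proves the claim.

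\begin{claim}\label{claim:Disc}
Every embedded cycle in $\bar L$ bounds a disc $D$ assembled from distinct polygons, with all vertices on $\partial D$. The cycle is at least as long as each polygon of $D$.
\end{claim}

Consider the last polygon in Claim~\ref{claim:Build} that contributes a new edge to the cycle. Either the cycle is this polygon, or it contains all of the polygon except the attaching edge. In the second case, replace that path by the attaching edge and use induction. This produces $D$. Call its interior edges \emph{diagonals}. We can assemble $D$ starting from any of its polygons. Attaching a polygon of length $\ell$ along a diagonal of length $\theta$ changes the perimeter by $\ell-2\theta$. This is nonnegative since $\ell\ge\pi$ and $\theta\le\pi/2$, and the claim follows.

\medskip
Now suppose that $\zeta$ is an embedded cycle of $L$ with $|\zeta|<2\pi$. Its image in $\bar L$ repeats no edge. If it repeated a vertex, it would contain two edge-disjoint cycles, each of length at least $\pi$. So the image is embedded and bounds a disc $D$ as above. This disc consists of fewer than $R$ polygons, all of them trigons, and
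\[
 |\zeta|=\pi+\sum_{\text{diagonals }\delta}\bigl(\pi-2|\delta|\bigr).
\]
Every term of the sum is nonnegative. Therefore
\begin{equation}\label{eq:Three}
 \text{no three diagonals have total length }\pi.
\end{equation}
In particular, every trigon of $D$ has an edge on $\partial D$.

\begin{claim}\label{claim:Fan}
Let $a$ be the apex of a trigon of $D$. In the linear order on the trigons of $D$ at $a$, some trigon with a different apex lies between two trigons with apex $a$.
\end{claim}

Each edge of $D$ at $a$ has a definite endpoint in $L$ lying over $a$. The first and last edges have the same endpoint, since $\zeta$ is a cycle in $L$. Crossing a trigon with another apex does not change the endpoint. Crossing one with apex $a$ and index $i$ changes it from the terminal end of some $e$ to the initial end of $ed_i$, or conversely.

By (C), a trigon is determined by its apex, its index and one leg. So adjacent trigons with apex $a$ have different indices. If the trigons with apex $a$ were consecutive, they would give a relation in $\Theta$ forbidden by (A). This proves the claim.

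\medskip
Let $S=abc$ be a trigon with apex $b$ lying between two trigons with apex $a$. Then $ab$ and $ac$ are diagonals, so $bc$ lies on $\partial D$. Thus $S$ is the first trigon at $b$. By Claim~\ref{claim:Fan} there are at least three trigons at $b$, so in the second one, $S'=abd$, the edge $bd$ is a diagonal. Then $ad$ lies on $\partial D$. Hence $S'$ is the only trigon at $a$ on its side of $S$, and it must have apex $a$.

The edge $ab$ is a corner of some tile $\sigma$, and it is a leg of both $S$ and $S'$. The base of a trigon has the length of the angle of $\Delta$ opposite the side on which the trigon arises. So the bases $ac$ and $bd$ have the lengths of the other two angles of $\sigma$. The diagonals $ab$, $ac$ and $bd$ therefore have total length $\pi$, contradicting \eqref{eq:Three}.
\end{proof}

\section{The Realization Theorem}\label{sec:Finite}

The group $F$ acts on $\widehat Y$ with finitely many orbits of edges and tiles. In this section we find a finite quotient in which no short cycles are created. The statement is in the spirit of Wise's Malnormal Special Quotient Theorem \cite{Wise}. We give a direct proof, using a map to a right-angled Coxeter group as in \cite{HW}.

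Let $H$ be the graph whose vertices are the bundles of $\widehat Y$ and whose edges are the corners of tiles.

\begin{prop}\label{prop:Cover}
There is a finite index subgroup $N\le F$ such that
\begin{enumerate}
\item an element of $N$ preserving a bundle fixes each of its edges,
\item $T/N$ has girth at least $3$ and $H/N$ has no loops, and
\item every closed path in $H/N$ with at most $R$ edges lifts to a closed path in $H$.
\end{enumerate}
\end{prop}

\begin{proof}
For a bundle $B$, let $T_B$ be the subtree spanned by the vertices $\tau$ with $B\subset A_\tau$. An edge $\tau\to\sigma$ lies in exactly three of these trees, namely those of the bundles of $\sigma$. If $B\ne B'$, then by (B) two edges of $T_B\cap T_{B'}$ with a common vertex both point towards it. So $T_B\cap T_{B'}$ is empty or a star with at most $\nu$ edges, where $\nu$ is the maximal valence of $T$.

\textbf{Step 1}\quad The subgroup $F_B$ fixing every edge of $B$ acts cocompactly on $T_B$. It is therefore finitely generated, and hence separable by Hall's theorem \cite{Hall}. The elements $g$ with $gT_B\cap T_B\ne\varnothing$ form finitely many double cosets of $F_B$, and there are finitely many orbits of bundles. So there is a finite index normal subgroup $N_0$ such that $T/N_0$ has girth greater than $3R^2\nu$ and
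\begin{equation}\label{eq:Sep}
 g\in N_0,\quad gT_B\cap T_B\ne\varnothing\quad\Longrightarrow\quad g\in F_B.
\end{equation}
Every subgroup $N\le N_0$ satisfies (1) and (2).

For such a subgroup, call the image of $T_B$ in $T/N$ a \emph{strand}. We regard the strands as indexed by the $N$--orbits of bundles. By \eqref{eq:Sep}, distinct strands lying over the same strand of $T/N_0$ are disjoint, and paths in strands lift to paths in strands. Two distinct strands thus meet in a forest whose components have at most $\nu$ edges.

\textbf{Step 2}\quad Let $\Gamma_1$ be the mod $2$ homology cover of $T/N_0$. We claim that two distinct strands of $\Gamma_1$ share at most $\nu$ edges. It suffices to show that their intersection is connected.

Join two common vertices by a path in each strand. The projections of the two paths define the same mod $2$ chain in $T/N_0$. This chain lies in the intersection of two distinct strands, which is a forest. So it is a possibly trivial arc. Its lift joins the given vertices inside both strands, as required.

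\textbf{Step 3}\quad Let $W$ be the right-angled Coxeter group generated by the edges of $\Gamma_1$, where two edges commute when they lie in a common strand. A path $p$ in $\Gamma_1$, or in a cover of $\Gamma_1$, determines the product $w(p)\in W$ of its edges. The edges of a strand $E$ generate a finite abelian group $W_E$, which injects into the abelianization of $W$.

Since $W$ is residually finite, it has a finite quotient $\overline W$ in which no nontrivial product of at most $R$ elements of the groups $W_E$ dies. Let $N$ be the kernel of $\pi_1\Gamma_1\to\overline W$.

It suffices to prove (3) for closed paths with distinct vertices. Indeed, any other closed path splits into two shorter ones at a repeated vertex, and closed lifts of these can be translated by $N$ to meet over that vertex.

So let $B_1,\dots,B_k$ be distinct vertices of $H/N$, with $k\le R$ and indices taken mod $k$. Suppose $B_i$ is joined to $B_{i+1}$ by a corner of the tile $\sigma_i\in T/N$. Choose a path $p_i$ from $\sigma_{i-1}$ to $\sigma_i$ in the strand of $B_i$. Let $E_i$ be the strand of $\Gamma_1$ below it, and let $S_i\subset E_i$ be the set of edges that the projection of $p_i$ crosses an odd number of times. Then $w_i=w(p_i)$ is the product of the elements of $S_i$. By the choice of $\overline W$, we have $w_1\cdots w_k=1$ in $W$. Put $u_i=w_1\cdots w_{i-1}$.

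\begin{claim}\label{claim:Coset}
If $i\ne j$ and $E_i=E_j=E$, then $u_i^{-1}u_j\notin W_E$.
\end{claim}

We have $u_i^{-1}u_j=w(p)$ for a path $p$ from $\sigma_{i-1}$ to $\sigma_{j-1}$. If $w(p)\in W_E$, then the mod $2$ chain of the projection of $p$ lies in $E$. As $E$ is connected, some path $q$ in $E$ has the same endpoints and the same chain. Then $w(q)=w(p)$, so $q$ lifts to a path from $\sigma_{i-1}$ to $\sigma_{j-1}$ in the strand of $B_i$. The strands of $B_i$ and $B_j$ therefore meet, although both lie over $E$. This contradiction proves the claim.

\begin{claim}
$|S_i|\le3R\nu$ for each $i$.
\end{claim}

We use two standard facts about $W$ (see \cite{Dav}). A closed path in its Cayley graph crosses the wall of each reflection an even number of times. The centralizer of a generator $s$ is the special subgroup generated by the generators commuting with $s$.

The subword $w_i$ crosses the wall of $u_isu_i^{-1}$ exactly once for each $s\in S_i$. So this reflection equals $u_js'u_j^{-1}$ for some $j\ne i$ and $s'\in S_j$. Abelianizing gives $s'=s$, and hence $u_i^{-1}u_j$ centralizes $s$.

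Fix $j$. If $E_j\ne E_i$, there are at most $\nu$ such $s$ by Step~2. If $E_j=E_i$, then by Claim~\ref{claim:Coset} a reduced word for $u_i^{-1}u_j$ contains a letter $t\notin E_i$. Each such $s$ commutes with $t$, and so lies in one of the three strands containing $t$. There are at most $3\nu$ possibilities. Summing over $j$ proves the claim.

\medskip
Since $|S_i|$ is less than the girth of $\Gamma_1$, the chain $S_i$ is a possibly trivial arc. It has the same image in $W$ as $p_i$, so we may replace $p_i$ by its lift. The closed path $p_1\cdots p_k$ now has length at most $3R^2\nu$, and therefore lifts to a closed path in $T$. The lift of $p_i$ lies in the tree of a bundle over $B_i$. By \eqref{eq:Sep}, this bundle contains the relevant sides of the lifted tiles $\sigma_{i-1}$ and $\sigma_i$. The lifted corners thus form a closed path in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Real}]
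Let $Y$ be the union of the tiles of $\widehat Y/N$. A cycle of length less than $2\pi$ in its link graph has at most $R$ edges. Its image in $H/N$ lifts to a closed path in $H$. Consecutive corners of this lift have $N$--equivalent ends in the same bundle, and these ends are equal by Proposition~\ref{prop:Cover}(1). So the cycle lifts to $L$, contradicting Proposition~\ref{prop:Link}. Thus $Y$ is nonpositively curved.

Define $f$ on a tile $\tau$ by $\Delta\to n\Delta\to A_\tau\to Y$. These maps agree on edges, since each sends $e$ to $ez_1,\dots,ez_n$. Assertions (1) and (2) follow.

We show by induction on $k$ that adjacent triangles of $n^k\Delta$ go to distinct tiles of $Y$. If they are children of the same triangle, they go to distinct vertices of $T$ at distance at most $2$, and these remain distinct in $T/N$. Otherwise they are the $i$th children along the common side of two adjacent triangles of $n^{k-1}\Delta$. Property (C) also holds in $T/N$, and the sides of a tile of $Y$ are distinct edges. So equality of the two children would force equality of their parents, contrary to the inductive hypothesis.

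It follows that the link of each interior point of $n^k\Delta$ immerses in a link of $Y$. It is a circle of length $2\pi$, so it embeds isometrically. Straight segments in the interior of $n^k\Delta$ therefore map to local geodesics. These lift to geodesics in the universal cover, which gives (3).
\end{proof}

\section{A $2$--complex whose group is not automatic}\label{sec:No}

In this section we prove Theorem~\ref{thm:No}. Apply Theorem~\ref{thm:Real} to the substitution of Proposition~\ref{prop:Pinwheel}. Let $X$ be the universal cover of a component of $Y$ containing a tile of shape $I$, and let $G$ be the group of deck transformations. This component is preserved by $f$, since each tile is its own corner child.

A \emph{supertile of level $l$} is a lift $\Phi\colon n^lI\to X$ of one of the maps in Theorem~\ref{thm:Real}(3). The number of $G$--orbits of supertiles of level $l$ is bounded independently of $l$. Suppose a copy of $I$ in $n^jI$ is marked by $x\mapsto a+Ax$, where $j\le l$, and put $r=n^{l-j}$. Then
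\begin{equation}\label{eq:Sub}
 x\longmapsto\Phi(ra+Ax)
\end{equation}
is a supertile of level $l-j$.

Suppose that $G$ is automatic. Let $\mathcal L$ be as in Theorem~\ref{thm:Auto}, and fix a deterministic automaton accepting it. A \emph{prefix} will mean a prefix of a word of $\mathcal L$, and $q(u)$ is the state reached by the prefix $u$. Fix $o\in X$. For each $z\in X$ choose a nearest orbit point $g_zo$, and put $h(z)=|w_{g_z}|$. Then $|h(z)-h(z')|=O(d(z,z')+1)$. A prefix can be completed to a word of $\mathcal L$ by adding boundedly many letters, so
\begin{equation}\label{eq:Prefix}
 h(\bar uo)=|u|+O(1)\qquad\text{for every prefix }u.
\end{equation}

The proof uses two lemmas. The first depends on $X$ being $2$--dimensional.

\begin{lem}\label{lem:Degree}
There is a constant $C$ with the following property. Let $s$ be a positive integer, and let $B\subset X$ be a flat disc of radius at least $Cs$ whose centre $y$ satisfies $d(o,y)>C$. Then there is a word $up\in\mathcal L$ with
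\[
 |p|=s,\qquad d(\bar uo,y)\le C,\qquad d(\overline{up}\,o,B)\le C.
\]
\end{lem}

\begin{proof}
Put $\psi(g)=w_g(|w_g|-s)$. By Theorem~\ref{thm:Auto}, $\psi$ is $2K$--Lipschitz, and it moves each element a distance at most $s$. Triangulate $B$ with cells of diameter at most $1$, and put $\Psi(z)=\psi(g_z)o$ for each vertex $z$. Extend by geodesic coning to a continuous map $\Psi\colon B\to X$. The images of cells have diameter bounded independently of $s$, and $d(z,\Psi(z))=O(s)$. So for large $C$, the geodesic homotopy from $\partial B$ to $\Psi(\partial B)$ misses $y$.

The link of $y$ in $B$ is an embedded circle in the link of $y$ in $X$, which is a graph. Hence $B$ is nonzero in $H_2(X,X-y)$. As $X$ is contractible, $\partial B$ is essential in $X-y$. It follows that $y\in\Psi(B)$.

Thus $\psi(g_z)o$ is within $C$ of $y$ for some vertex $z$. Since $d(o,y)>C$, we have $|w_{g_z}|>s$. Take $up=w_{g_z}$.
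\end{proof}

\begin{lem}\label{lem:Diff}
There are supertiles $\Phi_k$ of levels $l_k\to\infty$, lying at distance greater than $C$ from $o$, such that the functions
\[
 x\longmapsto n^{-l_k}\bigl(h\Phi_k(n^{l_k}x)-h\Phi_k(0)\bigr)
\]
converge uniformly on $I$ to a linear function $\xi$.
\end{lem}

\begin{proof}
Begin with one supertile of each level, translated far from $o$. By the Arzel\`a--Ascoli argument, a subsequence of the rescaled functions converges uniformly to a Lipschitz function on $I$. By Rademacher's theorem the limit is differentiable at an interior point $x_0$.

By Proposition~\ref{prop:Pinwheel}(1), for each $i\ge2$ the $i$th subdivision of $I$ contains a copy of $n^{-i}I$ within $O(n^{-i})$ of $x_0$. On this copy the limit function differs from its affine approximation at $x_0$ by $o(n^{-i})$. Pass to the corresponding supertiles \eqref{eq:Sub}, and take a diagonal subsequence along which the linear parts of the markings converge.
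\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:No}]
Let $b$ be the incentre of $I$ and $\iota$ its inradius. At each level $l$, choose representatives $\Phi$ of the $G$--orbits of supertiles so that $\Phi(n^lb)$ is uniformly close to $o$. Define the \emph{profile} of the supertile $\gamma\Phi$ to be $\Phi$ together with the set
\[
 \bigl\{\,(\gamma^{-1}\bar u,\ q(u))\ \big|\
 u\text{ is a prefix and }d(\bar uo,\gamma\Phi(n^lb))\le C\,\bigr\}.
\]
The elements $\gamma^{-1}\bar u$ lie in a fixed finite set. So there are at most $M$ profiles at each level, for some $M$ independent of the level. Fix $j$ with $|\Sigma_j|>4M$.

Take $\Phi_k$ from Lemma~\ref{lem:Diff} with $k$ large, and put $r=n^{l_k-j}$. Among the supertiles \eqref{eq:Sub} inside $\Phi_k$ there are three with the same profile, whose linear parts $A_1,A_2,A_3$ are distinct and have the same determinant. Write them as $\gamma_1\Phi$, $\gamma_2\Phi$ and $\gamma_3\Phi$. After passing to a subsequence, the $A_i$ do not depend on $k$.

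Apply Lemma~\ref{lem:Degree} to the inscribed disc of $\gamma_1\Phi$, with $s=\lfloor\iota r/C\rfloor$. We obtain a word $u_1p\in\mathcal L$ with $|p|=s$ and a vector $v$ with $|v|\le\iota r$. The point $\bar u_1o$ is within $C$ of $\gamma_1\Phi(rb)$, and $\overline{u_1p}\,o$ is within $C$ of $\gamma_1\Phi(rb+v)$.

Since the profiles agree, there are prefixes $u_2$ and $u_3$ with $q(u_i)=q(u_1)$ and $\gamma_i^{-1}\bar u_i=\gamma_1^{-1}\bar u_1$. Then $u_ip\in\mathcal L$, and the points $\bar u_io$ and $\overline{u_ip}\,o$ are within $C$ of $\gamma_i\Phi(rb)$ and $\gamma_i\Phi(rb+v)$. By \eqref{eq:Prefix},
\[
 h\bigl(\gamma_i\Phi(rb+v)\bigr)-h\bigl(\gamma_i\Phi(rb)\bigr)=s+O(1)
 \qquad(i=1,2,3).
\]
As $j$ is fixed, Lemma~\ref{lem:Diff} shows that the left side is $\xi(A_iv)+o(r)$. Let $v_\infty$ be a subsequential limit of $v/r$. Then
\[
 \xi(A_1v_\infty)=\xi(A_2v_\infty)=\xi(A_3v_\infty)=\iota/C.
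\]
In particular $\xi\ne0$ and $v_\infty\ne0$. The $A_iv_\infty$ are therefore three distinct points lying on both a circle and a line. This is impossible, so $G$ is not automatic.
\end{proof}

\section{Rational polygonal norms}\label{sec:Norms}

For the rest of the article, $G$ acts on $X$ as in Theorem~\ref{thm:Yes}. The cells of $X$ are convex, so $X$ is a locally finite simplicial complex. Choose an even integer $m\ge6$ such that every angle is an even multiple of $\pi/m$. The straight lines leaving vertices at multiples of $\pi/m$ may well be dense in $X$. In this section we bend them slightly, which will make their union a locally finite graph.

In the vector plane of a triangle, the rays making a multiple of $\pi/m$ with the sides bound $2m$ \emph{sectors}. Call a ray \emph{even} or \emph{odd} according to the parity of that multiple. If $e$ is a directed side and $c$ is a sector, let $k(e,c)\in\{0,\dots,m-1\}$ be the number of sectors between $e$ and $c$.

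Introduce an unknown $\lambda(e,k)$ for each $G$--orbit of undirected edges $e$ and each $k\in\{0,\dots,m-1\}$. Impose the equations
\[
 \lambda(e,m-1-k)=-\lambda(e,k),
 \qquad
 \sum_{i=1}^3\lambda\bigl(e_i,k(e_i,c)\bigr)=0,
\]
the second for every sector $c$ of every triangle with cyclically directed sides $e_1,e_2,e_3$. A solution defines linear forms $\ell_c$ on the plane of each triangle by $\ell_c(e)=\lambda(e,k(e,c))$. They satisfy $\ell_{-c}=-\ell_c$.

One solution is $\lambda(e,k)=|e|\cos\bigl((k+\frac12)\pi/m\bigr)$, for which $\ell_c$ is the inner product with the unit bisector of $c$. The system is finite, linear and homogeneous with integer coefficients, so its rational solutions are dense among its real solutions. Choose a rational solution so close to this one that, in every triangle, the $\ell_c$ are still the vertices of a convex $2m$--gon in the same cyclic order. Then scale it so that all $\lambda(e,k)$ are integers.

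\begin{defn}[Special directions]
Give each triangle the norm $\|v\|=\max_c\ell_c(v)$. The \emph{cone} of $c$ is the set where $\|v\|=\ell_c(v)$. The $2m$ rays bounding the cones are the \emph{special directions}. The special direction $u$ between the cones of $c$ and $c'$ spans the kernel of $\omega_u=\pm(\ell_c-\ell_{c'})$. It is given the parity of the ray between the sectors $c$ and $c'$.
\end{defn}

Opposite special directions have the same parity. Each side $e$ points in an even special direction, since the forms of both adjacent sectors take the value $\lambda(e,0)$ on $e$. In particular the norms agree on common edges. An edge lying in no triangle is given length $1$, and its directions are declared even and special.

From now on, lengths are measured with these norms, and $d$ is the infimum of the lengths of polygonal paths. This is a $G$--invariant metric, bi-Lipschitz to the original one. A \emph{special path} is a finite concatenation of segments in special directions.

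For $p\in X$, let $\Lambda_p$ be the graph whose vertices are the special directions at $p$ and whose edges are the cones at $p$. It is isomorphic to the Euclidean link of $p$ subdivided into arcs of length $\pi/m$. So it has girth at least $2m$, and adjacent vertices have opposite parity. \emph{Angles} will now be combinatorial distances in $\Lambda_p$. Thus a straight angle in a triangle is $m$.

When two triangles with a common edge are laid side by side in the plane, their sectors match, and the corresponding forms $\ell_c$ agree on that edge. Along any chain of triangles, each $\ell_c$ and each $\omega_u$ is therefore the differential of a continuous piecewise linear function. A special path crossing an edge at angle $m$ follows a level set of the function belonging to $\omega_u$, where $u$ is its direction.

In particular, an immersed path of length $k$ in $\Lambda_p$ determines a \emph{fan}, a chain of $k$ cones at $p$. Label the special directions along the fan by integers mod $2m$, so that its rays have labels $0,\dots,k$. Let $f_i$ be the function vanishing at $p$ whose differential is the form $\ell_c$ of the cone between labels $i$ and $i+1$. Along any segment, $f_i$ increases by at most the length. For a special segment, equality holds exactly when its label is $i$ or $i+1$.

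\begin{lem}\label{lem:Moves}
Let $\alpha$ be a special path with angle $k$ at $p$.
\begin{enumerate}
\item If $k\le m-2$, then $\alpha$ can be shortened.
\item If $k=m-1$, then near $p$ the path $\alpha$ follows two sides of an embedded disc $\Pi$ with four special sides. The disc is a product of intervals whose factors run in the incoming and outgoing directions of $\alpha$. All monotone special paths across it have the same length.
\end{enumerate}
\end{lem}

\begin{proof}
The case $k=0$ is a backtrack. Otherwise use the fan of a geodesic in $\Lambda_p$. The path enters along ray $0$ in direction $m$ and leaves along ray $k$ in direction $k$.

Suppose $k\le m-2$. For $0\le i<k$, the label $k+1$ lies strictly between $i+1$ and $i+m$. So the path in direction $k+1$ from a point of ray $0$ near $p$ crosses each cone in turn and reaches ray $k$. Its length equals the increment of $f_k$. The corresponding part of $\alpha$ is longer, since $m\notin\{k,k+1\}$.

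Suppose $k=m-1$. On each cone, the pair $(f_{m-2}-f_{m-1},\ f_0-f_{-1})$ is dual to the pair of directions $(0,m-1)$, up to positive factors. It therefore maps the fan homeomorphically to a neighbourhood of the origin in a quadrant. Let $\Pi$ be the preimage of a small rectangle at the origin. A path in directions $m-1$ and $m$ has length equal to the increment of $f_{m-1}$.
\end{proof}

Suppose that in case (2) the path passes from an odd direction to an even one. Replacing its two sides of $\Pi$ by the other two will be called a \emph{flip}.

\section{Normal paths}\label{sec:Normal}

In this section we show that the special paths admitting neither a shortening nor a flip join any two points in exactly one way.

\begin{defn}[Normal path]
A special path is \emph{normal} if at each interior point either its angle is at least $m$, or its angle is $m-1$ and it passes from an even direction to an odd one.
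\end{defn}

\begin{prop}\label{prop:Normal}
For any $x,y\in X$ there is a unique normal path from $x$ to $y$. Its length is $d(x,y)$.
\end{prop}

We first explain how disc diagrams will be used. Given finitely many special paths, extend their segments to chords of triangles and subdivide $X$ along these chords. The paths become edge paths, and the $2$--cells are convex polygons with special sides. The exterior angles of each such polygon sum to $2m$. In a reduced diagram over this subdivision, each interior vertex has total angle at least $2m$. If the diagram $D$ is a topological disc, the Combinatorial Gauss--Bonnet Theorem gives
\begin{equation}\label{eq:GB}
 \sum_{v\in\partial D}\bigl(m-\angle_D(v)\bigr)\ge2m.
\end{equation}

\begin{proof}[Proof of uniqueness]
Record parities as $0$ and $1$. A change of parity requires an odd angle. So at each interior point of a normal path,
\[
 m-\text{angle}\ \le\ \text{outgoing parity}-\text{incoming parity}.
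\]
Angles in a reduced diagram are at least the corresponding angles in $X$. The interior vertices of a normal boundary arc therefore contribute at most $1$ to \eqref{eq:GB}, with equality only if the arc starts in an even direction.

A simple closed subpath of a normal path would give $2m\le m+1$. So normal paths are embedded. Two distinct normal paths from $x$ to $y$ must then contain subpaths with a common initial point and a common terminal point that form a simple closed curve.

Let $a,b\ge1$ be the angles at these two points in a reduced diagram for the curve. By \eqref{eq:GB}, we have $2m\le(m-a)+(m-b)+2$. So equality holds throughout, $a=1$, and both subpaths start in even directions. But directions at angle $1$ have opposite parity.
\end{proof}

For existence we need a compactness argument, similar to Bridson's proof that polyhedral complexes are geodesic \cite[I.7]{BH}. A \emph{string} is a finite sequence of points in which consecutive terms lie in a common cell. Its length is the sum of the norms of the consecutive differences.

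\begin{lem}\label{lem:Strings}
There is a constant $C$ with the following property. Suppose no three consecutive terms of a string of length $\ell$ lie in a common cell. Then either it has at most $C(\ell+1)$ terms, or there is a strictly shorter string with the same endpoints and fewer terms.
\end{lem}

\begin{proof}
The cover of $X$ by open stars of vertices has a Lebesgue number. So if $C$ is large and the first alternative fails, then $m+5$ consecutive terms lie in the open star of a vertex $v$. Let $x_0,\dots,x_m$ be the middle ones.

The hypothesis prevents any $x_i$ from being $v$ or lying in an open triangle. It also implies that consecutive $x_i$ lie on distinct edges at $v$, and that consecutive segments $[x_i,x_{i+1}]$ lie in distinct triangles. These triangles form a fan with at least $2m$ cones.

Let $\rho$ denote the norm of position relative to $v$. Let $w$ and $w'$ be the points where the polygonal path $x_0\dots x_m$ meets rays $m$ and $2m$. We have $f_m=-\rho$ on rays $0$ and $2m$, and $f_m=\rho$ on ray $m$. So the path has length at least
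\[
 \bigl(\rho(x_0)+\rho(w)\bigr)+\bigl(\rho(w)+\rho(w')\bigr)+\bigl(\rho(x_m)-\rho(w')\bigr)
 >\rho(x_0)+\rho(x_m).
\]
Replace $x_1,\dots,x_{m-1}$ by $v$.
\end{proof}

\begin{proof}[Proof of existence]
The strings from $x$ to $y$ with a given number of terms form a compact set. So by Lemma~\ref{lem:Strings} there is a string of length $d(x,y)$. Call strings and paths from $x$ to $y$ of this length \emph{geodesic}.

We turn a string into a special path as follows. Write each difference of consecutive terms as a sum of vectors on the two rays of a cone, and traverse the even vector first. This stays in the relevant triangle, because the sides are special and so each barycentric coordinate is monotone in the directions of a cone. Length is preserved, and every special path arises from a string in this way.

Define a bounded measurable $2$--form $\Omega$ on $X$. Where the differential of $d(x,\cdot)$ exists and equals some $\ell_c$, let $\Omega$ be the Euclidean area form, oriented so that the even ray of the cone of $c$ precedes its odd ray. Elsewhere let $\Omega=0$. Fix a special geodesic $\alpha_0$. Since $X$ is contractible and $2$--dimensional, for any special geodesic $\alpha$ the cycle $\alpha-\alpha_0$ bounds a unique polygonal $2$--chain. Let $a(\alpha)$ be the integral of $\Omega$ over this chain.

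If a special geodesic can be flipped across $\Pi$, then every point of $\Pi$ lies on a geodesic. So $d(x,\cdot)-f_{m-1}$ is constant on $\Pi$. It follows that the flip increases $a$ by the area of $\Pi$.

Suppose three consecutive terms of a geodesic string lie in a common cell. The two differences then lie in a common cone. Deleting the middle term either leaves the special path unchanged or flips it across a parallelogram in that cell, so it does not decrease $a$. By Lemma~\ref{lem:Strings}, the supremum of $a$ can therefore be taken over geodesic strings with boundedly many terms. These form a compact set on which $a$ is continuous, so the supremum is attained. A maximizing path can be neither shortened nor flipped. By Lemma~\ref{lem:Moves} it is normal.
\end{proof}

\section{Complexes with rational angles have biautomatic groups}\label{sec:Yes}

In this section we deduce the fellow traveller property from the uniqueness of normal paths, and then prove Theorem~\ref{thm:Yes}.

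\begin{prop}\label{prop:FT}
There is a constant $K$ with the following property. Let $\alpha$ and $\alpha'$ be normal paths, parametrized by arclength and extended by constants. If they start at most $r$ apart and end at most $r$ apart, then $d(\alpha(t),\alpha'(t))\le Kr$ for all $t$.
\end{prop}

\begin{proof}
Join the initial points and the terminal points by special paths $\beta$ and $\beta'$ of length at most $r$. Let $D$ be a reduced disc diagram for the resulting loop. The map $D\to X$ is locally injective away from the vertices of $D$.

Extend a special chord of a $2$--cell of $D$ in both directions, crossing each interior edge at angle $m$, and stopping at a vertex or at $\partial D$. Its image in $X$ is normal in both directions. Edges of $D$ also have normal images, so by uniqueness the extension meets each edge at most once. It is therefore finite. Call it a \emph{leaf} if it contains no vertex. Only finitely many extensions fail to be leaves.

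Uniqueness of normal paths shows that leaves are embedded and that two distinct leaves meet at most once. It also shows that no leaf has both ends on $\alpha$ or both ends on $\alpha'$. Call a leaf \emph{exceptional} if it has an end on $\beta$ or $\beta'$. Every other leaf joins $\alpha$ to $\alpha'$.

\begin{claim}\label{claim:Cover}
Let $z$ be a point in an open $2$--cell of $D$ such that all $m$ special chords through $z$ extend to leaves. Then one of these leaves is exceptional.
\end{claim}

Suppose not. The leaves form $2m$ rays that meet only at $z$. Their endpoints occur on the boundary cycle in the cyclic order of the rays. So we can number the rays consecutively so that $\eta_1,\dots,\eta_m$ end on $\alpha$ in increasing order, while $\eta_{2m},\dots,\eta_{m+1}$ end on $\alpha'$ in increasing order.

The path entering $z$ along $\eta_1$ and leaving along $\eta_m$ has angle $m-1$ at $z$. It runs from a point of $\alpha$ to a later point, and it starts transversely to $\alpha$. By uniqueness it is not normal, so $\eta_1$ is odd. The same argument for $\alpha'$ shows that $\eta_{2m}$ is odd. But these two rays are adjacent. This contradiction proves the claim.

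\begin{claim}\label{claim:Measure}
There is a constant $C=C(X)$ with the following property. Let $\kappa$ be either $\alpha$ or a leaf that is not exceptional. Then the set of points of $\kappa$ lying on exceptional leaves has total length at most $Cr$.
\end{claim}

The exceptional leaves form finitely many bands of parallel leaves. Along each band the forms $|\omega_u|$ define an invariant transverse measure. On special segments not parallel to $u$, this measure is uniformly comparable to length, because there are finitely many orbits of triangles. Fewer than $m$ leaves start at each point of $\beta$ or $\beta'$, so the bands have total transverse measure $O(r)$. Each of their leaves meets $\kappa$ at most once, and the claim follows.

\medskip
Claim~\ref{claim:Cover} applies to all but finitely many points of any leaf. So by Claim~\ref{claim:Measure}, a leaf that is not exceptional has length at most $Cr$.

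Now consider a subpath of $\alpha$ of length greater than $Cr$. If it meets an open edge of $D$ lying on no $2$--cell, then that edge is also traversed by $\alpha'$, $\beta$ or $\beta'$, since $\alpha$ is embedded. In that case the subpath comes within $r$ of $\alpha'$. Otherwise, by Claim~\ref{claim:Measure}, it contains the end of a leaf that is not exceptional, and it comes within $Cr$ of $\alpha'$.

Hence every point $\alpha(t)$ lies within $(2C+1)r$ of some point $\alpha'(t')$. This is also true if $\alpha$ has length at most $Cr$. Both paths are geodesics, so for parameters in their domains we have $|t-t'|\le(2C+2)r$. Their lengths differ by at most $2r$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Yes}]
Call a chord of a triangle in a special direction $u$ \emph{integral} if $\omega_u(p-v)\in\Z$, where $p$ is a point of the chord and $v$ is a vertex of the triangle. The choice of $v$ is irrelevant, since $\omega_u$ takes integer values on the sides. Each triangle has finitely many integral chords. An integral chord continued across an edge at angle $m$ remains integral.

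Let $X^*$ be the union of the edges of $X$ and the integral chords. It is a connected graph on which $G$ acts properly and cocompactly. Its vertices have rational barycentric coordinates, so its edges have rational lengths. Subdivide it equivariantly so that all edges have the same length. Let $\mathcal P$ be the set of edge paths in $X^*$ that are normal in $X$. Membership in $\mathcal P$ is a $G$--invariant condition on pairs of consecutive edges.

We claim that a normal path between vertices of $X$ lies in $X^*$. Consider a part of it between consecutive visits to vertices of $X$. If it is an edge of $X$, there is nothing to prove. Otherwise its interior points have links of diameter at most $m$, so it never passes from odd to even. It therefore consists of at most two pieces with all angles equal to $m$. Each piece has an endpoint at a vertex of $X$, so it runs along integral chords. This proves the claim.

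By Proposition~\ref{prop:Normal}, any two vertices of $X$ are thus joined by a path in $\mathcal P$. The inclusion $X^*\to X$ is a quasi-isometry, and the combinatorial parametrization of a path in $X^*$ is proportional to arclength. So Proposition~\ref{prop:FT} supplies the remaining hypothesis of Theorem~\ref{thm:Sw}, and $G$ is biautomatic.
\end{proof}

\end{document}
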